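\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}

\title{Stationary and spontaneous weak solutions of the\\ Navier-Stokes equations up to the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct two nonzero weak solutions of the unforced 3D Navier-Stokes equations in the whole space. One is stationary, and the other starts from rest. Both are continuous in time with values in $L^p\cap H^s$ for every $2\le p<3$ and every $0\le s<1/2$, and neither endpoint can be reached. They are smooth away from a single point, near which the $d$-th derivatives are $O(|x|^{-1-d-\epsilon})$ for every $\epsilon>0$. The solutions are pairs of opposite laminar jets, obtained as limits of flows driven by a vanishing force. The main step is an a priori bound saying that a steady jet loses its momentum more slowly than any power of the distance. It is proved by a blow-up argument and an approximate Bernoulli law. The proof uses neither convex integration nor computer assistance.
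\end{abstract}

\section{Introduction and main result}

We consider the Navier-Stokes equations without force,
\begin{equation}\label{navier}
\partial_tu+(u\cdot\nabla)u+\nabla P-\Delta u=0,\qquad \dv u=0,\qquad t>0,\quad x\in\R^3.
\end{equation}
By a \emph{weak solution} we mean a divergence-free $u\in C([0,\infty);L^2(\R^3))$ such that
\begin{equation}\label{weak}
\frac{d}{dt}\int u\cdot X\,dx=\int\big(u\cdot\Delta X+u\otimes u:\nabla X\big)\,dx
\end{equation}
for every divergence-free $X\in C_c^\infty(\R^3)$. These are the finite energy mild solutions (see Fabes, Jones and Rivi\`ere \cite{FJR}). No energy inequality is imposed.

The solutions of Leray \cite{Leray34} have finite dissipation, $\nabla u\in L^2_{t,x}$, and this has a strong regularizing effect. Constantin \cite{Constantin} and Lions \cite{Lions} obtained integrable second derivatives. After the work of Vasseur \cite{Vasseur}, Choi and Vasseur \cite{CV} constructed solutions with $(-\Delta)^{\alpha/2}\nabla^du$ locally in weak-$L^{4/(d+\alpha+1)}$ for $d\ge1$ and $d+\alpha<3$. Vasseur and Yang \cite{VY} refined the case of second derivatives. As pointed out in \cite{CV}, the dissipation is the only norm of the solution that enters these estimates.

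It is natural to ask how much has to be known about a weak solution before the equation regularizes it. For bounds that are uniform in time, a sufficient condition is classical. Weak solutions are unique in $C_tL^3$, and hence in $C_tH^{1/2}$, by Furioli, Lemari\'e-Rieusset and Terraneo \cite{FLT} (see also Lions and Masmoudi \cite{LM}). They then agree with the smooth solutions of Kato \cite{Kato}.

In the other direction, Buckmaster and Vicol \cite{BV} used convex integration to construct weak solutions in $C_tH^s$ that start from rest, for a very small $s>0$. The problem of raising the exponent is discussed in their survey \cite{BVsurvey}. Nonzero stationary solutions of finite energy were constructed by Luo \cite{Luo} in dimensions $n\ge4$ and by Cheskidov and Luo \cite{CLstat} in dimension three. Cheskidov and Luo also proved that uniqueness fails just below $L^2_tL^\infty_x$ \cite{CLsharp}, and just below $C_tL^2$ in two dimensions \cite{CL2d}. For more recent constructions we refer to Cheskidov, Dai and Palasek \cite{CDP} and to Nguyen and Wang \cite{NW}. To our knowledge, in three dimensions all known solutions that are stationary or start from rest remain far from $C_tL^3$ and $C_tH^{1/2}$.

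A different line of work goes back to Jia and \v Sver\'ak \cite{JS}. It leads to non-unique Leray-Hopf solutions, with a force in Albritton, Bru\'e and Colombo \cite{ABC}, and without force in Hou, Wang and Yang \cite{HWY} (see also \cite{HQSZ}). The solutions of \cite{HWY} are bounded in $L^p$ for $2\le p<3$. They need a singular initial datum, since a Leray-Hopf solution can neither start from rest nor be stationary unless it vanishes.

In this paper we show that the classical condition is the exact threshold, already for the zero datum and for stationary solutions.

\begin{thm}\label{main}
There exist nonzero divergence-free fields $U_0$ and $U_{1/2}$, smooth in $\R^3\setminus\{0\}$, such that for $U=U_0$ and $U=U_{1/2}$, every integer $d\ge0$ and every $\epsilon>0$,
\begin{equation}\label{pointwise}
\begin{aligned}
|\nabla^dU(x)|&\le C_{d,\epsilon}\,|x|^{-1-d-\epsilon}&&\text{for }0<|x|\le3,\\
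|U(x)|+|x|\,|\curl U(x)|&\le C\,|x|^{-7/4}&&\text{for }|x|\ge3.
\end{aligned}
\end{equation}
They belong to $L^p(\R^3)\cap H^s(\R^3)$ for all $2\le p<3$ and $0\le s<1/2$, and they have the following properties.

\medskip
(I) $U_0$ is a stationary weak solution of \eqref{navier} in all of $\R^3$.

\medskip
(II) The field $u(t,x)=t^{-1/2}U_{1/2}(x/\sqrt t)$, extended by $u(0)=0$, is a weak solution of \eqref{navier}, and
\[
u\in C\big([0,\infty);L^p\cap H^s\big)\qquad\text{for all }2\le p<3,\quad 0\le s<\tfrac12 .
\]
\end{thm}

We add some comments on this statement.

\begin{rem}\label{rem_sharp}
The exponents are optimal. A weak solution that is continuous with values in $L^3$ coincides with Kato's solution by \cite{FLT}. Its energy then decreases strictly, unless it is zero. Hence neither (I) nor (II) can hold with $p=3$ or $s=1/2$. The same argument, started at $t=1$, shows that $U_0$ and $U_{1/2}$ are not in $L^3$ near the origin.
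\end{rem}

\begin{rem}
It follows from Sobolev's inequality that $\nabla U\notin L^{3/2}_{loc}$ and $\nabla^2U\notin L^1_{loc}$. So no bound in $C_tL^p$ with $p<3$, or in $C_tH^s$ with $s<1/2$, can replace the dissipation in the estimates of \cite{Constantin,Lions,CV}. Smallness does not help, because $\lambda U_0(\lambda x)$ tends to zero in these spaces as $\lambda\to\infty$.
\end{rem}

\begin{rem}
An isolated singularity of a stationary solution is removable if $u\in L^3$ or $u=o(|x|^{-1})$ (see Kim and Kozono \cite{KK}). The solutions of Landau \cite{Landau} have size $|x|^{-1}$, but they are driven by a Dirac force. By \v Sver\'ak \cite{Sverak} there are no other solutions homogeneous of degree $-1$. By Miura and Tsai \cite{MT}, a singularity bounded by a small multiple of $|x|^{-1}$ is removable when it carries no force. Part (I) gives a singularity that carries no force, is not removable, and is $O(|x|^{-1-\epsilon})$ for every $\epsilon>0$.
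\end{rem}

\begin{rem}
Our solutions have infinite dissipation, so they are not Leray-Hopf solutions. The theorem does not decide whether Leray-Hopf solutions satisfy the energy equality, or whether they lie in $L^{4,\infty}_{loc}$ as asked in \cite{CV}.
\end{rem}

The construction is suggested by the following heuristic, which is not used in the proof. Two opposite forces of size $a$, placed at $(0,0,\pm\delta)$, emit two jets. By Schlichting \cite{Schlichting}, a slender laminar jet entrains $8\pi$ units of volume per unit length and time, however large its momentum flux is. The flow outside the jets is therefore the sink $-4e_r/r$, where $r$ is the distance to the axis, and its pressure is $-8/r^2$. This suction acts across the plane of symmetry, and reduces the momentum flux at distance $\rho$ to about $a-16\pi\log(\rho/\delta)$. Such a logarithmic decay was found formally by Schneider \cite{Schneider} for a jet issuing from a wall. Our starting point is the observation that $a\approx16\pi\log(1/\delta)$ should then produce a flow of unit size at unit distance, while the pair of forces tends to zero in the sense of distributions.

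We now describe the proof. First, we solve the forced problem among axisymmetric flows whose vorticity has one sign in each half-space. The amplitude $a$ is regulated so that the flow has a fixed small size for $|x|\ge1$.

Second, we prove that $\int_{|x|<\rho}|u|^2\le C_\beta\rho^{1-\beta}$ for every $0<\beta<1$, uniformly in $\delta$. If this fails, we blow up at the worst scale and obtain steady flows with vanishing viscosity. The sign of the vorticity and an approximate Bernoulli law show that their total head is asymptotically nonpositive away from the axis. A virial identity then forces all the energy onto the axis. There the momentum flux cannot decrease outwards, which contradicts the choice of scale.

Several ideas in the second step are borrowed. The passage to an inviscid limit in a proof by contradiction is due to Leray \cite{Leray33}. It was combined with Bernoulli's law by Amick \cite{Amick} and by Korobkov, Pileckas and Russo \cite{KPR}. The maximum principle for the head was exploited by Gilbarg and Weinberger \cite{GW}, and for self-similar profiles by Ne\v cas, R\r u\v zi\v cka and \v Sver\'ak \cite{NRS}. Weighted identities in which the sign of the head controls the velocity go back to Frehse and R\r u\v zi\v cka \cite{FR}.

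Section \ref{prelim} introduces the forced problem and its blow-up, and states two main propositions. They are proved in Sections \ref{sec_exist} and \ref{sec_blow}. In Section \ref{sec_main} we deduce Theorem \ref{main}. The appendix contains the proofs of two technical lemmas.

\section{Preliminaries, definitions and main propositions}\label{prelim}

\noindent\textbf{Notation}

\medskip
We write $x=(x',z)$ and $r=|x'|$, and $e_r,e_\theta,e_z$ is the cylindrical frame. The ball of radius $\rho$ centered at $x$ is $B(x;\rho)$, and $B(\rho)=B(0;\rho)$. We call $\{r=0\}$ the \emph{axis} and $\{z=0\}$ the \emph{wall}, although there is no physical boundary. Integrals are over $\R^3$ unless another domain or the measure $dr\,dz$ is indicated. For a Lipschitz function $\varphi$ we set $\|\varphi\|_\rho=\|\varphi\|_{L^\infty}+\rho\|\nabla\varphi\|_{L^\infty}$.

Both parts of Theorem \ref{main} concern the system
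\begin{equation}\label{profile}
-\nu\Delta u-\kappa(u+x\cdot\nabla u)+(u\cdot\nabla)u+\nabla P=f,\qquad\dv u=0,
\end{equation}
with $\nu=1$, $f=0$, and $\kappa=0$ or $\kappa=1/2$. Its weak form is
\begin{equation}\label{weakprofile}
\int\Big(\nu u\cdot\Delta X-\kappa u\cdot(2X+x\cdot\nabla X)+u\otimes u:\nabla X+P\dv X+f\cdot X\Big)=0
\end{equation}
for $X\in C_c^\infty(\R^3)$.

\bigskip
\noindent\textbf{Symmetric fields}

\medskip
A field is \emph{symmetric} if $u=u_r(r,z)e_r+u_z(r,z)e_z$, with $u_r$ even and $u_z$ odd in $z$. Then $\curl u=\omega e_\theta$, where $\omega=\partial_zu_r-\partial_ru_z$ is odd in $z$. For such fields the curl of \eqref{profile} is the classical equation for $\Omega=\omega/r$:
\begin{equation}\label{Omega}
-\nu\Big(\Delta+\frac2r\partial_r\Big)\Omega+\dv\big((u-\kappa x)\Omega\big)=\frac{(\curl f)\cdot e_\theta}{r}.
\end{equation}

We use a variant of the usual lift of \eqref{Omega} to five dimensions, which removes both the axis and the wall. Write $y=(y',y'')\in\R^4\times\R^3$. A function on $\R^7$ is \emph{bi-radial} if it depends only on $r=|y'|$ and $z=|y''|$. We identify it with a function of $(r,z)$ that is even in $z$. Let $\cX$ be the Banach space of continuous bi-radial functions with finite norm
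\[
\|W\|_\cX=\sup_{y\in\R^7}(1+|y|)^{9/2}|W(y)|.
\]
For $W\in\cX$ we define
\begin{equation}\label{lift}
\Phi=(-\Delta_{\R^7})^{-1}W=c\,|y|^{-5}*W,\qquad\psi=r^2z\,\Phi,\qquad u[W]=\frac{\partial_r\psi\,e_z-\partial_z\psi\,e_r}{r}.
\end{equation}
The field $u=u[W]$ is symmetric and divergence-free, and its vorticity is $\omega=rzW$. In particular
\begin{equation}\label{stream}
\Big(\partial_r^2-\frac1r\partial_r+\partial_z^2\Big)\psi=-r\omega .
\end{equation}
The functions
\[
\alpha_1=\frac{u_r}{r}=-\Phi-z\partial_z\Phi,\qquad\alpha_2=\frac{u_z}{z}=2\Phi+r\partial_r\Phi
\]
are locally H\"older continuous on $\R^7$, and are bounded by $C\|W\|_\cX(1+|y|)^{-5/2}$. Hence
\[
\cN(W)=\sup_{|y|\ge1}|y|^{5/2}\big(|\alpha_1|+|\alpha_2|\big)
\]
is a continuous seminorm on $\cX$. For $V\in\cX$, with $\alpha_1,\alpha_2$ computed from $V$, we set
\[
\cL_VW=-\Delta_{\R^7}W+(\alpha_1-\kappa)\,y'\cdot\nabla_{y'}W+(\alpha_2-\kappa)\,y''\cdot\nabla_{y''}W+(\alpha_2-4\kappa)W.
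\]
For bi-radial $W$, the function $z\cL_VW$ is the left side of \eqref{Omega} with $\nu=1$, $u=u[V]$ and $\Omega=zW$.

\bigskip
\noindent\textbf{Two lemmas}

\medskip
The first lemma records that interior estimates for steady solutions are polynomial. The second says that a vorticity of one sign produces an anisotropic stress. Both are proved in the appendix.

\begin{lem}\label{lem_reg}
Let $u$ be a smooth solution of \eqref{profile} with $\nu=1$ and $\kappa\ge0$ near $\overline{B(x_0;2)}$. Let $d\ge0$ and
\[
A=2+\|u\|_{L^2(B(x_0;2))}+\kappa(1+|x_0|)+\|f\|_{C^d(B(x_0;2))}.
\]
Then $|\nabla^du|\le C_dA^{m_d}$ on $B(x_0;1)$, where $C_d$ and $m_d$ depend only on $d$.
\end{lem}

\begin{lem}\label{lem_aniso}
Let $\omega(r,z)\ge0$ be such that $\omega e_\theta\in C_c^\infty(\R^3)$, and let $v=\curl(-\Delta)^{-1}(\omega e_\theta)$. Then $\int v_z^2\ge\int v_r^2$.
\end{lem}

\medskip
\noindent\textbf{Definition of (Problem I-$\delta$): two opposite forces}

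\medskip
Fix $\kappa\in\{0,1/2\}$ and $\eta=1/10$. Fix also a radial nonincreasing $g\in C_c^\infty(B(1))$ with $\int g=1$. For $0<\delta\le1/4$ let
\[
f_\delta(x)=\frac1{\delta^6}\Big[g\Big(\frac{x-\delta e_z}{\delta^2}\Big)-g\Big(\frac{x+\delta e_z}{\delta^2}\Big)\Big]e_z.
\]
This force is supported in $B(2\delta)\cap\{r\le2\delta|z|\}$. Its curl is $rz\,\Sigma_\delta\,e_\theta$, where $\Sigma_\delta\ge0$ is a smooth bi-radial function.

\begin{defn}
A solution of (Problem I-$\delta$) is a pair $(W,a)$, with $W\in\cX\cap C^2(\R^7)$ and $0\le a\le1/\delta$, such that
\[
\cL_WW=a\Sigma_\delta,\qquad W\ge0,\qquad\cN(W)\le\eta .
\]
\end{defn}

We will see in Lemma \ref{lem_prop} that $u[W]$ then solves \eqref{profile} with $\nu=1$ and $f=af_\delta$.

\bigskip
\noindent\textbf{Definition of (Problem II-$\nu$): the blow-up}

\medskip
Fix $0<\beta<1$ and $C_0\ge1$.

\begin{defn}
Let $0<\nu<1$. A solution of (Problem II-$\nu$) is a smooth solution $(v,Q)$ in $\R^3$ of
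\begin{equation}\label{II}
-\nu\Delta v-\lambda(v+x\cdot\nabla v)+(v\cdot\nabla)v+\nabla Q=he_z,\qquad0\le\lambda\le2\nu,
\end{equation}
with the following properties.
\begin{itemize}
\item[(H1)] $v=u[W]$ for some $W\in\cX$ with $W\ge0$. The pressure $Q$ is axisymmetric, even in $z$, and tends to zero at infinity.
\item[(H2)] $zh\ge0$, and $h$ is supported in $\{r\le C_0\nu^{1/2}|z|\}$.
\item[(H3)] For every $\rho>0$ and every Lipschitz $\varphi$ supported in $B(\rho)$,
\[
\int_{B(\rho)}|v|^2\le\rho^{1-\beta},\qquad\Big|\int Q\varphi\Big|\le C_0\,\rho^{1-\beta}\|\varphi\|_\rho .
\]
\end{itemize}
\end{defn}

\medskip
\noindent\textbf{The main propositions}

\medskip
The first proposition provides the approximate solutions.

\begin{prop}\label{prop_exist}
For every $0<\delta\le1/4$, (Problem I-$\delta$) has a solution $(W,a)$ such that $a=1/\delta$ or $\cN(W)\ge\eta/2$.
\end{prop}

The second is the heart of the paper. Note that a jet of constant momentum flux has energy proportional to $\rho$ in $B(\rho)$. So (H3) asks for a definite loss of momentum at large distances, and the proposition says that this cannot happen at high Reynolds number.

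\begin{prop}\label{prop_blow}
Let $(v_n,Q_n)$ be solutions of (Problem II-$\nu_n$), with the same $\beta$ and $C_0$, and let $\nu_n\to0$. Then $v_n\to0$ in $L^2_{loc}(\R^3)$.
\end{prop}

\section{Proof of Proposition \ref{prop_exist}}\label{sec_exist}

We solve the linear problem first. We then collect the properties of solutions of (Problem I-$\delta$), and conclude by a fixed point argument.

\subsection{The linear problem}

\begin{lem}\label{lem_lin}
Let $V\in\cX$ with $\cN(V)\le\eta$. Let $\Sigma\ge0$ be smooth, bi-radial and supported in $\{|y|<2\}$. Then $\cL_VW=\Sigma$ has a unique solution $W\in\cX\cap C^2$. It is nonnegative, it is bounded in terms of $\|V\|_\cX$ and $\Sigma$, and
\begin{equation}\label{barrier}
W(y)\le\Big(\frac2{|y|}\Big)^{19/4}\max_{|\bar y|=2}W(\bar y)\qquad\text{for }|y|\ge2.
\end{equation}
\end{lem}

\begin{proof}
For $|y|\ge1$ we have
\[
\cL_V|y|^{-m}\ge\big(m(5-m)-(m+1)\eta\big)|y|^{-m-2}+\kappa(m-4)|y|^{-m}.
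\]
This is nonnegative for $m=19/4$ and for $m=17/4$.

Let $W\ge0$ be bi-radial and $C^2$ in $\{|y|\le R\}$, and suppose that it vanishes for $|y|=R$. We integrate the left side of \eqref{Omega}, with $\Omega=zW$, against $r\,dr\,dz$ over the quarter disc. The transport term gives zero. The term $-\frac2r\partial_r\Omega$ and the flux through the arc give nonnegative contributions. What remains is the flux through the wall, so
\begin{equation}\label{flux}
\iint z\,\cL_VW\;r\,dr\,dz\ \ge\ \int_0^RW(r,0)\,r\,dr .
\end{equation}
The principal Dirichlet eigenfunction of $\cL_V$ in $\{|y|<R\}$ is positive and simple, hence bi-radial. By \eqref{flux} its eigenvalue is positive. Therefore $\cL_V$ satisfies the maximum principle in this ball and in its subdomains \cite{BNV}.

For $R>4$ let $W_R$ solve $\cL_VW_R=\Sigma$ in $\{|y|<R\}$ with zero boundary values. It is bi-radial, nonnegative and increasing in $R$. By \eqref{flux}, $\inf_{|y|\le2}W_R\le C(\Sigma)$. Harnack's inequality \cite[Theorems 8.17 and 8.18]{GT} then bounds $\sup_{|y|\le2}W_R$ in terms of $\|V\|_\cX$ and $\Sigma$. Comparison with $|y|^{-19/4}$ gives \eqref{barrier} for $W_R$. We let $R\to\infty$ and obtain $W$.

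For uniqueness, let $W^*$ be the solution just constructed for a source that equals $1$ in the unit ball. Let $w>0$ be smooth and equal to $|y|^{-17/4}$ for $|y|\ge1$. For a large constant $K$, the function $\overline W=w+KW^*$ satisfies $\cL_V\overline W\ge0$. If $W\in\cX$ and $\cL_VW=0$, then for every $\epsilon>0$ we have $|W|\le\epsilon\overline W$ on all large spheres, and hence inside them. So $W=0$.
\end{proof}

\subsection{Properties of solutions of (Problem I-$\delta$)}

\begin{lem}\label{lem_prop}
Let $(W,a)$ solve (Problem I-$\delta$) and let $u=u[W]$. Then $u$ is a smooth solution of \eqref{profile} with $\nu=1$, $f=af_\delta$ and
\begin{equation}\label{pressure}
P=-\Delta^{-1}\partial_i\partial_j(u_iu_j)+\Delta^{-1}\dv f .
\end{equation}
The pressure tends to zero at infinity. Moreover, with absolute constants,
\begin{gather}
W\le C|y|^{-19/4}\ \text{ for }|y|\ge2,\qquad|\alpha_1|+|\alpha_2|\le C|y|^{-11/4}\ \text{ for }|y|\ge3,\label{decay}\\
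\|\nabla u\|_{L^2}\le C\delta^{-2}.\label{energy}
\end{gather}
\end{lem}

\begin{proof}
The coefficients of $\cL_W$ have one more derivative than $W$. So $W$ and $u$ are smooth, by Schauder estimates.

At the point $(r,z)=(0,1)$ we have $2\Phi=\alpha_2\le\eta$. Since $W\ge0$, \eqref{lift} gives $\int_{|y|<4}W\,dy\le C$. In $\{1<|y|<4\}$ the source vanishes, and the coefficients of $\cL_W$ are bounded by an absolute constant. Hence $W\le C$ for $|y|=2$, by the local maximum principle. Now \eqref{barrier} gives the first bound in \eqref{decay}, and the second follows from \eqref{lift}.

In particular $u$ and $\curl u$ lie in $L^2\cap L^\infty$, so $\nabla u\in L^2\cap L^4$. The function $P$ defined by \eqref{pressure} then lies in $L^2\cap W^{1,4}$, and so it tends to zero at infinity. The difference of the two sides of \eqref{profile} has zero divergence by \eqref{pressure}, and zero curl by \eqref{Omega}. It is therefore harmonic. It is also a sum of derivatives of bounded functions and of functions tending to zero. The mean value property on large balls shows that it vanishes.

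Finally we test \eqref{profile} with $u$, using a cutoff that tends to $1$. We get
\[
\|\nabla u\|_{L^2}^2+\frac\kappa2\|u\|_{L^2}^2=\int f\cdot u\le C\|f\|_{L^{6/5}}\|\nabla u\|_{L^2}.
\]
Since $\|f\|_{L^{6/5}}\le Ca/\delta\le C\delta^{-2}$, this proves \eqref{energy}.
\end{proof}

\subsection{The fixed point}

\begin{proof}[Proof of Proposition \ref{prop_exist}]
Let $\vartheta:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,\eta/2]$ and to $0$ on $[\eta,\infty)$. For $V\in\cX$ put $a(V)=\delta^{-1}\vartheta(\cN(V))$. If $\cN(V)\le\eta$, let $T(V)$ be the solution of $\cL_VW=a(V)\Sigma_\delta$ given by Lemma \ref{lem_lin}. Otherwise let $T(V)=0$.

Since $19/4>9/2$, Lemma \ref{lem_lin} and Schauder estimates show that $T$ maps bounded sets to sets that are precompact in $\cX$ and in $C^2_{loc}$. Together with uniqueness, this also shows that $T$ is continuous.

Suppose that $W=\tau T(W)$ for some $\tau\in[0,1]$. Then $\cN(W)<\eta$, because $\cN(W)\ge\eta$ would give $W=0$. So $(W,\tau a(W))$ solves (Problem I-$\delta$). By \eqref{energy} and Lemma \ref{lem_reg}, the norm of $u[W]$ in $C^3(B(3))$ is bounded in terms of $\delta$. This bounds $W=\omega/(rz)$ for $|y|\le2$. With \eqref{decay} we obtain $\|W\|_\cX\le C(\delta)$.

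By the Leray-Schauder theorem \cite[Theorem 11.3]{GT}, $T$ has a fixed point $W$. If $\cN(W)<\eta/2$, then $a(W)=1/\delta$.
\end{proof}

\section{Proof of Proposition \ref{prop_blow}}\label{sec_blow}

In this section we usually drop the index $n$, and all statements hold for $n$ large. Constants $C$ may depend on $\beta$ and $C_0$, but not on $n$. The functions $\omega$, $\Omega$, $\Phi$ and $\psi$ are those of $v$. They are nonnegative in $\{z\ge0\}$.

We set
\[
L=\log(1/\nu).
\]
A positive quantity is \emph{moderate} if it lies between $L^{-A}$ and $L^A$ for some $A$ independent of $n$. We write $F\lessapprox G$ if $F/G$ is bounded by a moderate quantity. For moderate $s<\ell$ we consider the rectangle
\[
\cR(s,\ell)=[s,\ell]\times[0,\ell]
\]
of the $(r,z)$-plane. By (H2), the force vanishes near any such rectangle. We apply Lemma \ref{lem_reg} to $v/\nu$, rescaled from balls of radius $s/4$, and use (H3). This gives the crude bound
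\begin{equation}\label{crude}
|v|+|\nabla v|+|\nabla^2v|\le\nu^{-C_1}\qquad\text{on }\cR(s,\ell),
\end{equation}
with an absolute constant $C_1$.

Subsections \ref{sub_wall}--\ref{sub_head} show that the head is asymptotically nonpositive off the axis. The proof is completed in Subsections \ref{sub_off} and \ref{sub_on}.

\subsection{The head, the wall and the mass of the vorticity}\label{sub_wall}

The total head is
\[
H=Q+\frac{|v|^2}2-\lambda\,x\cdot v .
\]
Where $h=0$, equation \eqref{II} reads
\begin{equation}\label{gradH}
\nabla H=(v-\lambda x)\times\curl v-\nu\curl\curl v .
\end{equation}
Taking the divergence, we find
\begin{equation}\label{subsol}
\nu\Delta H-(v-\lambda x)\cdot\nabla H=\nu\,\omega^2\ge0 .
\end{equation}
So $H$ obeys the maximum principle in every subdomain of $\cR(s,\ell)$.

On the wall $\omega=0$, and \eqref{gradH} gives $\partial_rH=\nu\,\partial_z\omega\ge0$. By (H1), $H$ tends to zero at infinity. Also $v_r=-r\Phi\le0$ on the wall. Consequently
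\begin{equation}\label{wall}
H\le0\qquad\text{and}\qquad Q\le-\tfrac12v_r^2\qquad\text{on }\{z=0\}.
\end{equation}

\begin{lem}\label{lem_mass}
Let $e=|\omega|+|v|/r$. For moderate $s<\ell$,
\[
\iint_{\cR(s,\ell)}e\,dr\,dz\le C\,\frac{\ell^{1-\beta/2}}s .
\]
\end{lem}

\begin{proof}
We first estimate $v_r$ on the wall. Let $t$ be moderate and put $\xi=\zeta(r)b(z)$. Here $\zeta=\zeta_0(r/t)^2$, where $\zeta_0\in C_c^\infty(1/2,4)$ equals $1$ on $[1,2]$. The function $b$ is a cutoff at scale $t$ that equals $1$ near $z=0$. We multiply the $z$-component of \eqref{II} by $\xi$ and integrate over $\{z>0\}$. On the wall, $v_z=0$ and $\partial_zv_z=-\frac1r\partial_r(rv_r)$. We obtain
\begin{align*}
-\int_{z=0}Q\,\zeta\,dx'={}&\int_{z>0}\Big(v_z\,v\cdot\nabla\xi+Q\,\partial_z\xi+\nu v_z\Delta\xi-\lambda v_z(2\xi+x\cdot\nabla\xi)\Big)\,dx\\
&-\nu\int_{z=0}v_r\,\zeta'\,dx'.
\end{align*}
By (H3), applied for the pressure to the even extension of $\partial_z\xi$, the first two terms on the right are at most $Ct^{-\beta}$. The next two are $\lessapprox\nu$. The last is at most $\frac14\int v_r^2\zeta\,dx'+C\nu^2$. Using \eqref{wall} and the Cauchy-Schwarz inequality, we get
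\begin{equation}\label{trace}
\int_t^{2t}|v_r(r,0)|\,dr\le\Big(\int_t^{2t}v_r(r,0)^2\,r\,dr\Big)^{1/2}\le Ct^{-\beta/2}.
\end{equation}

Next, by (H3),
\[
\iint_{\cR(s/2,2\ell)}\frac{|v|}r\,dr\,dz\le\Big(\iint|v|^2r\,dr\,dz\Big)^{1/2}\Big(\iint\frac{dr\,dz}{r^3}\Big)^{1/2}\le C\frac{\ell^{1-\beta/2}}s .
\]
Let $0\le\chi\le1$ equal $1$ on $\cR(s,\ell)$, vanish in $\{z\ge0\}\setminus\cR(s/2,2\ell)$, and satisfy $|\nabla\chi|\le C/r$. An integration by parts gives
\[
\iint_{z>0}\omega\chi\,dr\,dz\le\int_{s/2}^{2\ell}|v_r(r,0)|\,dr+C\iint_{\cR(s/2,2\ell)}\frac{|v|}r\,dr\,dz .
\]
Summing \eqref{trace} over dyadic $t$, we bound the first term on the right by $Cs^{-\beta/2}\le C\ell^{1-\beta/2}/s$. Since $\omega\ge0$ for $z>0$, the lemma follows.
\end{proof}

\subsection{An approximate Bernoulli law}\label{sub_bern}

By a \emph{segment} of $\cR(s,\ell)$ we mean its intersection with a horizontal or a vertical line. The \emph{position} of the segment is its constant coordinate. The next lemma says that on most segments the velocity is bounded up to a logarithm.

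\begin{lem}\label{lem_seg}
Let $s<\ell$ be moderate. Let $I$ be an interval of positions of moderate length $d$, and set
\[
m=\frac{\ell^{1-\beta/2}}{s\,d}.
\]
For all positions in $I$ outside a set of measure $d/10$, the corresponding segment $\sigma$ of $\cR(s,\ell)$ satisfies
\begin{equation}\label{segment}
\int_\sigma\omega\le Cm,\qquad\sup_\sigma|v|\le CLm .
\end{equation}
\end{lem}

\begin{proof}
Let $x$ have coordinates $(r,z)\in\cR(s,\ell)$. We recover the product of $v$ and a cutoff at scale $r$ from its curl and its divergence. This gives
\[
|v(x)|\le C\int_{B(x;r/4)}\frac{|\omega(\bar x)|}{|x-\bar x|^2}\,d\bar x+\frac C{r^3}\int_{B(x;r/4)}|v| .
\]
Let $S_t$ be the square of the $(r,z)$-plane with center $(r,z)$ and side $2t$. For $t\le r/4$, the ball $B(x;t)$ meets each circle around the axis in an arc of length at most $Ct$. Hence $\int_{B(x;t)}|\omega|\le Ct\iint_{S_t}|\omega|\,dr\,dz$, and the same holds for $|v|$.

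By \eqref{crude}, the region $|x-\bar x|\le\nu^{C_1+2}$ contributes at most $\nu$ to the first integral. The rest of that integral consists of at most $CL$ dyadic shells. Therefore
\begin{equation}\label{logbound}
|v(x)|\le CL\sup_{0<t\le r/4}\frac1t\iint_{S_t}e\,dr\,dz+\nu .
\end{equation}

Consider horizontal segments; the vertical case is the same. Let $G(z)=\int_{s/2}^{2\ell}e\,dr$ for $|z|\le2\ell$, and $G(z)=0$ otherwise. By Lemma \ref{lem_mass} and symmetry, $\|G\|_{L^1}\le Cmd$. So the Hardy-Littlewood maximal function of $G$ is at most $Cm$ outside a set of measure $d/10$. This maximal function controls both $\int_\sigma\omega$ and the supremum in \eqref{logbound}. Since $m$ is moderate, the term $\nu$ can be absorbed.
\end{proof}

Since $v\times\curl v=-\Omega\nabla\psi$, we can write \eqref{gradH} as
\begin{equation}\label{bernoulli}
\nabla H=-\Omega\nabla\psi+E,\qquad E=-\lambda\,x\times\curl v-\nu\curl\curl v .
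\end{equation}
If $E$ vanished, $H$ would be constant along streamlines. We now show that $E$ is smaller than a power of $\nu$.

\begin{lem}\label{lem_bern}
For moderate $s<\ell$ we have $\iint_{\cR(s,\ell)}|E|^2\,dr\,dz\lessapprox\nu^{1/4}$.
\end{lem}

\begin{proof}
For $j=0,1,2,\dots$ let $\cR_j=\cR(2^{-j}s,2^j\ell)$ and $Y_j=1+\iint_{\cR_j}|\nabla\Omega|^2\,dr\,dz$. By Lemma \ref{lem_seg} and Chebyshev's inequality, there is a rectangle $\cR'$ between $\cR_j$ and $\cR_{j+1}$, with its base on the wall, whose other three sides $\Gamma$ satisfy
\[
\sup_\Gamma|v|\lessapprox1,\qquad\int_\Gamma\Omega\lessapprox1,\qquad\int_\Gamma|\nabla\Omega|^2\lessapprox Y_{j+1}.
\]
The one-dimensional Gagliardo-Nirenberg inequality gives $\sup_\Gamma\Omega\lessapprox Y_{j+1}^{1/3}$. Hence
\[
\int_\Gamma\Omega^2\lessapprox Y_{j+1}^{1/3},\qquad\int_\Gamma\Omega|\nabla\Omega|\lessapprox Y_{j+1}^{2/3}.
\]
The two-dimensional inequality and Lemma \ref{lem_mass} give $\iint_{\cR'}\Omega^2\,dr\,dz\lessapprox Y_{j+1}^{1/2}$.

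We multiply \eqref{Omega}, with $(v,\lambda)$ in place of $(u,\kappa)$, by $r\Omega$, and integrate over $\cR'$. There are no boundary terms on the wall, where $\Omega=0$. Since $\lambda\le2\nu$, we find
\[
\nu\iint_{\cR'}|\nabla\Omega|^2\,dr\,dz\lessapprox\int_\Gamma\Omega^2+\nu\int_\Gamma\Omega|\nabla\Omega|+\nu\iint_{\cR'}\Omega^2\,dr\,dz .
\]
It follows that
\[
Y_j\lessapprox\nu^{-1}Y_{j+1}^{1/3}+Y_{j+1}^{2/3}.
\]
Thus $Y_{j+1}\lessapprox\nu^{-\gamma}$ implies $Y_j\lessapprox\nu^{-\gamma'}$, where $\gamma'=\max(1+\gamma/3,\,2\gamma/3)$. The iterates of $\gamma\mapsto\gamma'$ converge to $3/2$. By \eqref{crude}, $Y_j\lessapprox\nu^{-2C_1}$ for each fixed $j$. So a fixed number of steps gives $Y_0\lessapprox\nu^{-7/4}$.

Finally, $|E|\lessapprox\nu(\Omega+|\nabla\Omega|)$ on $\cR_0$. We conclude with Poincar\'e's inequality, using $\Omega=0$ on the wall.
\end{proof}

We call a segment \emph{good} if it satisfies \eqref{segment} and $\int_\sigma|E|\le\nu^{1/10}$. By Lemmas \ref{lem_seg} and \ref{lem_bern}, at least four fifths of the positions in $I$ are good. Since $|\Omega\nabla\psi|=\omega|v|$, every subsegment $\sigma'$ of a good segment satisfies
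\begin{equation}\label{osc}
\osc_{\sigma'}H\le CLm\int_{\sigma'}\omega+\nu^{1/10}\le CLm^2 .
\end{equation}

\subsection{The sign of the head away from the axis}\label{sub_head}

\begin{lem}\label{lem_head}
Let $M\ge1$ and $K=[1/M,M]\times[0,M]$. Then $\iint_K\max(H,0)\,dr\,dz\to0$ as $n\to\infty$.
\end{lem}

\begin{proof}
In this proof the constants may also depend on $M$.

\medskip
\emph{Step 1: two first bounds.} Three good segments of $\cR(1/(2M),2M)$, together with the wall, bound a rectangle that contains $K$. For these segments $m\le C$. By \eqref{wall}, \eqref{osc} and the maximum principle, $H\le CL$ on $K$. So the part of $K$ where $z\le L^{-2}$ is negligible, and it is enough to prove
\begin{equation}\label{goal}
H\le C/L\qquad\text{on }K\cap\{z\ge L^{-2}\}.
\end{equation}
Choose a good vertical segment $\sigma_1=\{r_1\}\times[0,2L]$ of $\cR(L,2L)$. Here $m\le C/L$, so \eqref{wall} and \eqref{osc} give
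\begin{equation}\label{sigma1}
H\le C/L\qquad\text{on }\sigma_1 .
\end{equation}
We distinguish two cases, according to the size of
\[
\mu=\iint_{K'}\omega\,dr\,dz,\qquad K'=\Big[\frac1{2M},2L\Big]\times\Big[\frac1{2L^2},2M\Big].
\]

\emph{Step 2: the case $\mu\le L^{-10}$.} Choose three good segments of $\cR(1/(2M),2L)$, with positions
\[
r\in\Big[\frac1{2M},\frac1M\Big],\qquad z\in\Big[\frac1{2L^2},\frac1{L^2}\Big],\qquad z\in[M,2M].
\]
For them $m\le CL^3$. By Chebyshev's inequality we may also require $\int_{\sigma\cap K'}\omega\le CL^2\mu$. Together with $\sigma_1$, they bound a rectangle in $K'$ that contains $K\cap\{z\ge L^{-2}\}$. By \eqref{osc}, $H$ oscillates by at most $CL^{-4}$ on each of the three new sides. Now \eqref{goal} follows from \eqref{sigma1} and the maximum principle.

\medskip
\emph{Step 3: the case $\mu>L^{-10}$, choice of a large rectangle.} In \eqref{lift} the integrand is nonnegative, and $W\,dy=c\,\omega\,r^2z\,dr\,dz$. So $\Phi\ge cL^{-7}\mu$ and $\psi\ge cL^{-9}\mu$ on $K'$. Therefore
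\begin{equation}\label{psilow}
\psi>2k\quad\text{on }K',\qquad\text{where }k=L^{-20}.
\end{equation}
Put $R=L^{42/\beta}$ and $s=k^2/(RL)$. We choose $D=(r_3,r_2)\times(0,z_2)$, a rectangle containing $K'$, as follows.

For the right side we take a good vertical segment $r=r_2$ of $\cR(R,2R)$. As in \eqref{sigma1}, $H\le CL/R^2\le C/L$ on it.

For the top we take a good horizontal segment $z=z_2\in[R,2R]$ of $\cR(k,2R)$. Here $m\le CR^{-\beta/2}/k$, so $H$ oscillates on it by at most $CLR^{-\beta}k^{-2}=C/L$. It meets the right side, and hence $H\le C/L$ on it. By (H3) we may also require $\int_0^{2R}v_z(r,z_2)^2r\,dr\le CR^{-\beta}$. We always have
\begin{equation}\label{psiaxis}
\psi(r,z)^2=\Big(\int_0^rv_z\,\bar r\,d\bar r\Big)^2\le\frac{r^2}2\int_0^rv_z^2\,\bar r\,d\bar r .
\end{equation}
It follows that $\psi(r,z_2)<k$ for $r\le k$.

For the left side, (H3) allows us to choose $r_3\in[s,2s]$ with $\int_0^{2R}(\partial_z\psi)^2(r_3,z)\,dz\le CR$. By \eqref{psiaxis} and (H3), also $\int_0^{2R}\psi^2(r_3,z)\,dz\le Cs^2R$. Since $\psi(r_3,0)=0$, we get $\psi^2\le CsR<k^2$ on the left side.

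Finally, $\psi=0$ on the wall. We have shown that
\begin{equation}\label{boundary}
H\le C/L\qquad\text{at every point of }\partial D\text{ where }\psi\ge k .
\end{equation}

\emph{Step 4: the case $\mu>L^{-10}$, conclusion.} By the coarea formula, (H3) and Lemma \ref{lem_bern},
\[
\frac1k\int_k^{2k}\Big(\int_{\{\psi=t\}\cap D}|E|\Big)\,dt\le\frac1k\iint_D|E|\,r|v|\,dr\,dz\lessapprox\nu^{1/8}.
\]
By Sard's theorem, $\psi$ has a regular value $t\in(k,2k)$ such that $\int_{\{\psi=t\}\cap D}|E|\le\nu^{1/10}$. By \eqref{bernoulli}, $H$ oscillates by at most $\nu^{1/10}$ on each component of $\{\psi=t\}\cap D$.

Let $\mathcal O$ be the component of $\{\psi>t\}\cap D$ that contains $K'$; it exists by \eqref{psilow}. By the maximum principle, it is enough to show that $H\le C/L$ on $\partial\mathcal O$. On $\partial\mathcal O\cap\partial D$ this is \eqref{boundary}. Any other point of $\partial\mathcal O$ lies on a component $\Gamma$ of $\{\psi=t\}\cap D$. This is a smooth curve, and $\mathcal O$ is adjacent to it on one side.

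If $\Gamma$ is not a closed curve, its closure meets $\partial D$ at a point where $\psi=t$. Then \eqref{boundary} gives $H\le C/L$ on $\Gamma$.

If $\Gamma$ is a closed curve, then $\psi\ge t$ inside it, by \eqref{stream} and the minimum principle. Since $\nabla\psi\ne0$ on $\Gamma$, the set $\mathcal O$ lies inside $\Gamma$. So $\Gamma$ separates the point $(r_1,1)\in K'$ from the point $(r_1,0)$, and must meet $\sigma_1$. Then \eqref{sigma1} gives $H\le C/L$ on $\Gamma$.

This proves \eqref{goal} in the second case.
\end{proof}

\subsection{Convergence away from the axis}\label{sub_off}

We test \eqref{II} with a horizontal field, which sees neither the force nor the momentum flux along the axis. Let $w=(1+|x|^2)^{-1}$. A direct computation gives, for symmetric $v$,
\begin{equation}\label{algebra}
\begin{gathered}
\dv(wx')=2w^2(1+z^2),\\
v\otimes v:\nabla(wx')-\frac{|v|^2}2\dv(wx')=-w^2\big((x\cdot v)^2+v_z^2\big).
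\end{gathered}
\end{equation}

Fix $0<\epsilon<1$ and $R>1$, independent of $n$. Let $\chi(r)$ be smooth, zero near $r=0$, equal to $1$ for $r\ge\epsilon$, and such that $0\le r\chi'\le\epsilon$. Let $\theta_R$ be a radial cutoff at scale $R$, equal to $1$ on $B(R)$ and supported in $B(2R)$. For $X=\theta_R\chi\,wx'$ we have $\dv X=\varphi+\tilde\varphi$, where
\[
\varphi=\theta_R\big(\chi\dv(wx')+r\chi'w\big),\qquad\tilde\varphi=\chi w\,x'\cdot\nabla\theta_R .
\]
The function $\varphi$ is nonnegative and has compact support in $\{r>0\}$. Also $\|\tilde\varphi\|_{2R}\le CR^{-2}$, because $x'\cdot\nabla\theta_R$ contains the factor $r^2$. So $|\int Q\tilde\varphi|\le CR^{-1}$ by (H3).

We insert $X$ in the weak form of \eqref{II}. The terms with $\nu$ or $\lambda$ tend to zero, and $he_z\cdot X=0$. In $\int Q\varphi$ we substitute $Q=H-|v|^2/2+\lambda x\cdot v$. By \eqref{algebra},
\[
\int\theta_R\chi\,w^2\big((x\cdot v)^2+v_z^2\big)\le\int H\varphi+\frac\epsilon2\int w|v|^2+\frac CR+o(1).
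\]
By (H3), $\int w|v|^2\le C$. By Lemma \ref{lem_head} and symmetry, $\limsup\int H\varphi\le0$. We let $n\to\infty$, and then $\epsilon\to0$ and $R\to\infty$. The quadratic form on the left is positive definite in $(v_r,v_z)$ for $r>0$. Hence
\begin{equation}\label{offaxis}
v_n\to0\qquad\text{in }L^2_{loc}(\{r>0\}).
\end{equation}

\subsection{Convergence on the axis}\label{sub_on}

By (H3) and \eqref{offaxis}, $v_n\rightharpoonup0$ weakly in $L^2_{loc}(\R^3)$. Along a subsequence, $v_{n,z}^2$ and $v_{n,r}^2$ converge weakly to measures $\mu_z$ and $\mu_r$ carried by the axis. We regard them as even measures on $\R$. They satisfy
\begin{equation}\label{growth}
(\mu_z+\mu_r)\big((-\rho,\rho)\big)\le\rho^{1-\beta}\qquad\text{for all }\rho>0.
\end{equation}
In particular they have no atom at $0$. It remains to show that they vanish on $(0,\infty)$.

First, $\mu_z\ge\mu_r$ on $(0,\infty)$. To see this, let $\xi\ge0$ be an axisymmetric function in $C_c^\infty(\{z>0\})$, and put $\tilde v_n=\curl(-\Delta)^{-1}(\xi\omega_ne_\theta)$. The field $\xi v_n-\tilde v_n$ has curl $\nabla\xi\times v_n$ and divergence $v_n\cdot\nabla\xi$. These have a fixed compact support and tend to zero weakly in $L^2$, hence strongly in $\dot H^{-1}$. So $\xi v_n-\tilde v_n\to0$ in $L^2$. Lemma \ref{lem_aniso}, applied to $\tilde v_n$, gives $\int\xi^2\,d\mu_z\ge\int\xi^2\,d\mu_r$.

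Second, the momentum flux is monotone. Let $\zeta\ge0$ belong to $C_c^\infty(0,\infty)$, and let $\chi_0(r)$ be a cutoff equal to $1$ for $r\le1$. Put $\Psi=\frac12r^2\chi_0(r)\zeta(z)$ and
\begin{equation}\label{testaxis}
X_\zeta=\frac{\partial_r\Psi\,e_z-\partial_z\Psi\,e_r}{r}.
\end{equation}
This field is smooth, compactly supported and divergence-free. For $r\le1$ it equals $\zeta e_z-\frac12\zeta'x'$. By (H2), $he_z\cdot X_\zeta\ge0$ for large $n$. The weak form of \eqref{II} therefore gives, in the limit,
\[
\int\zeta'\,d\Big(\mu_z-\frac12\mu_r\Big)\le0 .
\]
So $\mu_z-\frac12\mu_r$ is a nondecreasing function on $(0,\infty)$. It is nonnegative, because it dominates $\frac12\mu_z$. By \eqref{growth} and $\beta>0$, it must vanish. Hence $\mu_z=\mu_r=0$.

The argument applies to every subsequence, so Proposition \ref{prop_blow} is proved.\qed

\section{Proof of the main theorem}\label{sec_main}

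We first deduce from Proposition \ref{prop_blow} a bound that is uniform in $\delta$. We then let $\delta\to0$.

\subsection{The uniform estimate}

\begin{lem}\label{lem_uniform}
For every $0<\beta<1$ there is $C_\beta$, independent of $\delta$, such that every solution $(W,a)$ of (Problem I-$\delta$) satisfies, with $u=u[W]$,
\[
\int_{B(\rho)}|u|^2\le C_\beta\,\rho^{1-\beta}\quad\text{for all }\rho>0,\qquad a\le C_\beta\,\delta^{-\beta}.
\]
\end{lem}

\begin{proof}
Let
\[
N=\sup_{\rho>0}\rho^{\beta-1}\int_{B(\rho)}|u|^2 .
\]
Since $u$ is smooth and lies in $L^2$, the supremum is finite and attained. We begin by bounding the force and the pressure in terms of $N$.

Take $X_\zeta$ as in \eqref{testaxis}, with a fixed $\zeta$ equal to $1$ on $[3/4,5/4]$. Then $X_\zeta(x/\delta)$ equals $e_z$ on the upper half of the support of $f_\delta$, and zero on the lower half. Inserting it in \eqref{weakprofile}, we get
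\begin{equation}\label{abound}
a\le\frac C\delta\int_{B(C\delta)}|u|^2+\frac C{\delta^2}\int_{B(C\delta)}|u|\le C(1+N)\,\delta^{-\beta}.
\end{equation}

Let $\varphi$ be Lipschitz and supported in $B(\rho)$, and let $Z=\nabla\Delta^{-1}\varphi$. Then
\[
|Z|\le C\rho\|\varphi\|_\rho,\qquad|\nabla Z|\le C\|\varphi\|_\rho(1+|x|/\rho)^{-3}.
\]
By \eqref{pressure}, $\int P\varphi=-\int u\otimes u:\nabla Z-a\int f_\delta\cdot Z$. The two halves of $f_\delta$ are opposite translates of each other, so $|\int f_\delta\cdot Z|\le C\min(\delta,\rho)\|\varphi\|_\rho$. With \eqref{abound} this yields
\begin{equation}\label{pbound}
\Big|\int P\varphi\Big|\le C(1+N)\,\rho^{1-\beta}\|\varphi\|_\rho .
\end{equation}

In view of \eqref{abound}, it is enough to bound $N$. Suppose that $N_n\to\infty$ along a sequence of solutions $u_n$ of (Problem I-$\delta_n$), and let the supremum be attained at $\rho_n$. Since $\cN\le\eta$, we have $|u_n|\le|x|^{-3/2}$ for $|x|\ge1$. For $\rho\ge2$ this gives
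\[
\rho^{\beta-1}\int_{B(\rho)}|u_n|^2\le2^{\beta-1}N_n+C .
\]
Hence $\rho_n\le2$ for large $n$. We define $\nu_n$ by
\[
\nu_n^{-2}=\frac1{\rho_n}\int_{B(\rho_n)}|u_n|^2=N_n\rho_n^{-\beta}.
\]
Then $\nu_n\to0$. By Sobolev's inequality and \eqref{energy}, $\nu_n^{-2}\le C\rho_n\|u_n\|_{L^6}^2\le C\delta_n^{-4}$. That is, $\delta_n\le C\nu_n^{1/2}$.

Now set
\[
v_n(x)=\nu_n\rho_n\,u_n(\rho_nx),\qquad Q_n(x)=\nu_n^2\rho_n^2\,P_n(\rho_nx).
\]
This pair solves \eqref{II} with $\nu=\nu_n$ and $\lambda=\kappa\rho_n^2\nu_n\le2\nu_n$. Property (H1) follows from Lemma \ref{lem_prop}. Property (H2) holds because the force is supported in the cone $\{r\le2\delta_n|z|\}$. Property (H3) follows from the choice of $\rho_n$ and from \eqref{pbound}. The constant $C_0$ does not depend on $n$.

So $v_n\to0$ in $L^2_{loc}$ by Proposition \ref{prop_blow}. But $\int_{B(1)}|v_n|^2=1$, a contradiction.
\end{proof}

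\subsection{Construction of the profiles}

Fix $\kappa\in\{0,1/2\}$. Let $(W_\delta,a_\delta)$ be given by Proposition \ref{prop_exist}, and let $u_\delta=u[W_\delta]$. Lemma \ref{lem_uniform} with $\beta=1/2$ gives $a_\delta\le C\delta^{-1/2}$. For small $\delta$ this excludes $a_\delta=1/\delta$, and therefore
\begin{equation}\label{nontrivial}
\cN(W_\delta)\ge\eta/2 .
\end{equation}
It also shows that the force disappears in the limit: for $X\in C_c^\infty(\R^3)$,
\begin{equation}\label{noforce}
\Big|a_\delta\int f_\delta\cdot X\Big|\le C\delta^{1/2}\|\nabla X\|_{L^\infty}\longrightarrow0 .
\end{equation}

Let $4\delta\le|x|\le3$. The force vanishes in $B(x;|x|/2)$. We rescale this ball to radius $2$ by the Navier-Stokes scaling and apply Lemma \ref{lem_reg}. By Lemma \ref{lem_uniform} we may take $A\le C_\beta|x|^{-\beta/2}$, so that
\[
|\nabla^du_\delta(x)|\le C_{d,\beta}\,|x|^{-1-d-m_d\beta/2}\qquad\text{for every }0<\beta<1 .
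\]
The same two lemmas bound all derivatives of $u_\delta$ on compact subsets of $\{|x|\ge3\}$, uniformly in $\delta$. Hence, along a sequence $\delta\to0$, $u_\delta$ converges in $C^\infty_{loc}(\R^3\setminus\{0\})$ to a field $U_\kappa$. Since $\beta$ is arbitrary, $U_\kappa$ satisfies the first line of \eqref{pointwise}. The second line follows from \eqref{decay}.

By Lemma \ref{lem_uniform} near the origin and \eqref{decay} near infinity, the convergence also holds in $L^2(\R^3)$. So $U_\kappa$ is divergence-free in $\R^3$. We pass to the limit in \eqref{weakprofile}, using \eqref{noforce}, and obtain
\begin{equation}\label{limit}
\int\big(U_\kappa\cdot\Delta X+U_\kappa\otimes U_\kappa:\nabla X\big)=\kappa\int U_\kappa\cdot(2X+x\cdot\nabla X)
\end{equation}
for every divergence-free $X\in C_c^\infty(\R^3)$. The support of $X$ may contain the origin.

The field $U_\kappa$ is not zero. Otherwise $u_\delta\to0$ in $C^1_{loc}(\R^3\setminus\{0\})$. By symmetry, $\alpha_1$ and $\alpha_2$ would then tend to zero uniformly on each set $\{1\le|y|\le R\}$. For $|y|\ge R\ge3$, \eqref{decay} gives $|y|^{5/2}(|\alpha_1|+|\alpha_2|)\le CR^{-1/4}$. Thus $\cN(W_\delta)\to0$, contrary to \eqref{nontrivial}.

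\subsection{Proof of parts (I) and (II)}

By \eqref{pointwise}, $U_\kappa\in L^p(\R^3)$ for $2\le p<3$. Let $\chi$ be a cutoff equal to $1$ near the origin. Then $\chi U_\kappa\in W^{1,q}$ for every $q<3/2$, and so $\chi U_\kappa\in H^s$ for every $s<1/2$ by Sobolev embedding. The field $(1-\chi)U_\kappa$ lies in $L^2$ together with its curl and its divergence, so it lies in $H^1$. Hence $U_\kappa\in H^s$ for $0\le s<1/2$.

For $\kappa=0$, \eqref{limit} is part (I).

For $\kappa=1/2$, write $U=U_{1/2}$ and $u(t,x)=t^{-1/2}U(x/\sqrt t)$. Let $X\in C_c^\infty(\R^3)$ be divergence-free, and put $X_t(x)=X(\sqrt t\,x)$. Then $\int u(t)\cdot X=t\int U\cdot X_t$. By \eqref{limit}, for $t>0$,
\begin{align*}
\frac d{dt}\int u\cdot X&=\frac12\int U\cdot(2X_t+x\cdot\nabla X_t)\\
&=\int\big(U\cdot\Delta X_t+U\otimes U:\nabla X_t\big)=\int\big(u\cdot\Delta X+u\otimes u:\nabla X\big).
\end{align*}
This is \eqref{weak}. Dilations act continuously on $L^p$ and on $H^s$, and
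\[
\|u(t)\|_{L^p}=t^{\frac3{2p}-\frac12}\|U\|_{L^p},\qquad\|u(t)\|_{\dot H^s}=t^{\frac14-\frac s2}\|U\|_{\dot H^s}.
\]
Both exponents of $t$ are positive for $p<3$ and $s<1/2$. So $u$ is continuous up to $t=0$, with $u(0)=0$. This proves part (II) and completes the proof of Theorem \ref{main}.\qed

\section*{A. Appendix: proofs of the technical lemmas}

\begin{proof}[Proof of Lemma \ref{lem_reg}]
Write $B_t=B(x_0;t)$ and $Y(t)=\|\nabla u\|_{L^2(B_t)}$. For $3/2\le s<t\le2$, let $\chi\in C_c^\infty(B_t)$ be a cutoff equal to $1$ on $B_s$, with $|\nabla\chi|\le C/(t-s)$. The function $u\cdot\nabla\chi$ has mean zero. Bogovski\u\i's operator \cite[Section III.3]{Galdi} gives a field $b$, vanishing on $\partial B_t$, such that
\[
\dv b=u\cdot\nabla\chi,\qquad\|\nabla b\|_{L^q(B_t)}\le\frac C{t-s}\|u\|_{L^q(B_t)}\quad\text{for }q=2,3 .
\]
We test the equation with the divergence-free field $\chi u-b$. The convective term equals $-\frac12\int|u|^2u\cdot\nabla\chi+\int u\otimes u:\nabla b$. Hence
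\[
Y(s)^2\le\frac C{t-s}\Big(\|u\|_{L^3(B_t)}^3+A^2\big(A+Y(t)\big)\Big).
\]
By interpolation, $\|u\|^3_{L^3(B_t)}\le CA^{3/2}(A+Y(t))^{3/2}$. Young's inequality then gives
\[
Y(s)^2\le\frac12Y(t)^2+\frac{CA^6}{(t-s)^4}.
\]
We iterate along the radii $t_j=2-\frac12(9/10)^j$. Since $\frac12(10/9)^4<1$, we obtain $Y(3/2)\le CA^3$.

Now write the equation as $-\Delta u+\nabla P=G$. We apply interior elliptic estimates to $-\Delta\curl u=\curl G$ and to $-\Delta u=\curl\curl u$. For $s<t$ and $1<q<\infty$ they give
\[
\|u\|_{W^{j+2,q}(B_s)}\le C\big(\|G\|_{W^{j,q}(B_t)}+\|u\|_{L^2(B_t)}\big).
\]
Starting from $u\in H^1$, we bound $u$ successively in $W^{2,3/2},H^2,H^3,\dots,H^{d+2}$, on a decreasing sequence of balls containing $B_1$. At each step $G$ is bounded by a quadratic expression in $A$ and the previous norm. So all bounds are polynomial in $A$, and Sobolev embedding finishes the proof.
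\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_aniso}]
Let $\mathbf w=\omega e_\theta$. The potential $(-\Delta)^{-1}\mathbf w$ is parallel to $e_\theta$, so $|v_r|=|\partial_z(-\Delta)^{-1}\mathbf w|$. Thus $\int|v|^2$ and $\int v_r^2$ are the quadratic forms in $\mathbf w$ with Fourier multipliers $|\xi|^{-2}$ and $\xi_3^2|\xi|^{-4}$. The corresponding kernels are
\[
\frac1{4\pi|x|}\qquad\text{and}\qquad\frac{\partial_z^2|x|}{8\pi}=\frac1{8\pi}\Big(\frac1{|x|}-\frac{z^2}{|x|^3}\Big).
\]
Therefore
\[
\int(v_z^2-v_r^2)=\int|v|^2-2\int v_r^2=\frac1{4\pi}\iint\frac{(z-\bar z)^2}{|x-\bar x|^3}\,\omega(x)\,\omega(\bar x)\cos\theta\;dx\,d\bar x,
\]
where $\theta$ is the angle between $x'$ and $\bar x'$. For fixed $r,z,\bar r,\bar z$, the function $|x-\bar x|^{-3}$ is nondecreasing in $\cos\theta$. So its integral against $\cos\theta\,d\theta$ is nonnegative. Since $\omega\ge0$, the lemma follows.
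\end{proof}

\end{document}
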